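\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{clm}[pro]{Claim}
\newtheorem{qn}[pro]{Question}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{ex}[pro]{Example}

\theoremstyle{remark}
\newtheorem*{note}{Note}

\newcommand{\RR}{\mathbb R}
\newcommand{\maxtb}{\overline{\mathrm{tb}}}
\newcommand{\maxsl}{\overline{\mathrm{sl}}}
\newcommand{\id}{\mathrm{id}}

\title{Mutant links have the same bridge number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a link in $S^3$, and let $K'$ be obtained from $K$ by Conway mutation. We prove that $K$ and $K'$ have the same bridge number. We also prove that they have the same maximal Thurston--Bennequin number and the same maximal self-linking number. It follows that they have the same arc index and the same braid index. No hypothesis is placed on the link or on the Conway sphere.
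\end{abstract}
\maketitle

\noindent
Keywords: Mutation, Bridge Number, Braid Index, Arc Index

\section{Introduction}

Suppose a sphere $Q$ meets a link $K \subset S^3$ in four points. One can remove a ball bounded by $Q$, give it a half turn, and put it back. The resulting link $K'$ is called a {\it mutant} of $K$. Mutants share their Alexander, Jones, HOMFLYPT and Kauffman polynomials, their double branched covers, and their hyperbolic volumes \cite{ruberman}. They need not have the same genus \cite{gabai}. Less is known about the other invariants that are defined by minimizing over all pictures of a link, because a minimal picture may bear no visible relation to $Q$. For the unknotting number the question is part of Problem 1.69 of \cite{kirby}, and Gordon and Luecke have shown that mutation preserves unknotting number one \cite{gl}. Here we take up three other classical invariants.

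\begin{qn}
\label{q:main}
Must mutant links have the same bridge number? Must they have the same braid index, and the same arc index?
\end{qn}

As far as we know, these equalities were known only in families where the invariants can be computed outright. For the bridge number such families include the Montesinos links \cite{bz} and the arborescent links with many twigs \cite{bbkm}. The closest general results we know of are inequalities for the bridge number of a Conway product, due to Scharlemann and Tomova \cite{sto} and to Blair \cite{blair}. We answer all three parts of Question \ref{q:main} affirmatively.

\medskip
\noindent {\bf Theorem \ref{t:main}.} {\it If $K'$ is a mutant of a link $K \subset S^3$ then $K$ and $K'$ have the same bridge number.}
\medskip

\noindent {\bf Theorem \ref{t:contact}.} {\it If $K'$ is a mutant of an oriented link $K \subset S^3$ then $K$ and $K'$ have the same maximal Thurston--Bennequin number, maximal self-linking number, arc index and braid index.}
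\medskip

Greene has shown that non-split alternating links with the same oriented double branched cover are related by mutations \cite{greene}. By Theorem \ref{t:main} such links have the same bridge number.

The proof of Theorem \ref{t:main} resembles Bachman's proof of Gordon's conjecture \cite{bachman}. To compare a Heegaard surface with a summing sphere, Bachman passes through a sequence of generalized Heegaard splittings, in the sense of Scharlemann and Thompson \cite{sth}. He exchanges the order of disjoint handles, keeps track of the total genus, and studies a sequence which admits no further reduction. We treat a bridge sphere and a Conway sphere in a similar way. In Section \ref{s:GBP} we define {\it generalized bridge positions} and assign to each a {\it weight}. In Section \ref{s:amalgamation} we show that the least possible weight is twice the bridge number. These are Morse theoretic versions of the multiple bridge surfaces of Hayashi and Shimokawa \cite{hs} and of the net extent of Taylor and Tomova \cite{tt}.

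In Section \ref{s:reducing} we build $Q$ out of horizontal and vertical pieces, and give two reductions which preserve the weight. They play the part of Schultens's removal of inessential saddles \cite{schultens}, and the first resembles the exchange move of Birman and Menasco \cite{bm}. A summing sphere always reduces to a level sphere. A Conway sphere need not (Section \ref{s:example}). The main point of the paper is that when it does not, it reduces to a zigzag, and the levels meet one of its two sides in disks and spheres only (Lemmas \ref{l:zigzag} and \ref{l:disks}). The disks allow us to adjust heights until the zigzag is symmetric, and then the mutation can be performed at no cost.

The proof of Theorem \ref{t:contact} is independent of this. It also works by making the Conway sphere symmetric, but it does so with Giroux's convex surfaces \cite{giroux}, which Etnyre and Honda used to study connected sums of Legendrian knots \cite{eh}. This is done in Section \ref{s:convex}. The passage to the arc index and the braid index relies on theorems of Dynnikov and Prasolov \cite{dp}.

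\section{Definitions}

\subsection{Mutation}
\label{s:mutation}
Let $K$ be a link in $S^3$. If a sphere $Q$ is transverse to $K$ then the points of $P=Q \cap K$ are its {\it punctures}. All isotopies of $Q$ are through spheres transverse to $K$. We denote the two balls bounded by $Q$ by $B$ and $B'$. A {\it Conway sphere} is a sphere with four punctures. We do not require it to be essential.

Let $Q$ be a Conway sphere. Let $\tau$ be an orientation preserving involution of $Q$ which preserves $P$ and fixes no point of $P$. Regluing $B'$ to $B$ by $\tau$ produces a link $K' \subset S^3$, called a {\it mutant} of $K$. Note that $K$ is in turn a mutant of $K'$. If $K$ is oriented then $\tau$ either preserves the two punctures at which $K$ enters $B'$, or exchanges them with the other two. In the first case $K'$ inherits an orientation. In the second we orient $K'$ by reversing all of $K \cap B'$.

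The involution $\tau$ acts on $P$ as a product of two transpositions, and its class in the mapping class group of $(Q,P)$ depends only on this permutation (see Section 2.2.5 of \cite{fm}). We will use this as follows. Let $\Gamma$ be the group of order four generated by the half turns of the unit sphere about the coordinate axes. {\it However we identify $Q$ with the unit sphere, if $P$ becomes an orbit of $\Gamma$ then each mutation along $Q$ is realized by an element of $\Gamma$.}

\subsection{Bridge number}
A collection of properly embedded arcs in a ball is a {\it trivial tangle} if the arcs can be simultaneously isotoped into the boundary. A {\it bridge sphere} for $K$ is a sphere which cuts $(S^3,K)$ into two trivial tangles. The {\it bridge number} $b(K)$ is half the least number of punctures of a bridge sphere.

\subsection{Reeb trees}
Let $Y$ be a compact, connected manifold, and let $f:Y \to \RR$ be a function which is a fiber bundle away from finitely many levels. The {\it Reeb graph} of $f$ is obtained from $Y$ by collapsing each component of each level set to a point. For the functions considered below it is a finite graph. Every loop in it lifts, up to homotopy, to a loop in $Y$. Hence it is a tree when $Y$ is a ball or a sphere. We will twice use the fact that a locally injective path in a tree is injective.

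\section{Generalized Bridge Positions}
\label{s:GBP}

In what follows $(r,\theta,z)$ denote cylindrical coordinates. The words ``above" and ``below" refer to the values of a Morse function.

\begin{dfn}
A Morse function $f:S^3 \to \RR$ is {\it adapted} to $K$ if near each critical point of $f|_K$ there are coordinates in which $K$ is the $z$-axis and
\[f=\mbox{constant} \pm z^2 \pm r^2.\]
Let $c_i$ be the number of critical points of $f$ of index $i$, and let $k_i$ be the number of these that lie on $K$. Set
\[e(f)=c_1+c_2-c_0-c_3, \qquad w(f)=k_0+k_3-k_1-k_2.\]
We call $w(f)$ the {\it weight} of $f$. If $f$ is adapted to $K$ and $e(f)=-2$ then $f$ is a {\it generalized bridge position (GBP)} of $K$.
\end{dfn}

The minima of $f|_K$ are thus the critical points of index 0 or 2 on $K$, and the maxima are those of index 1 or 3.

\begin{note}
The contribution of a critical point to $e(f)$ and to $w(f)$ is unchanged when $f$ is replaced by $-f$. This is the reason for writing both quantities symmetrically.
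\end{note}

\begin{ex}
\label{e:bridge}
A trivial tangle with $b$ arcs is built from $b$ 0-handles, each containing an unknotted arc, and $b-1$ 1-handles which miss the arcs. Describing one side of a bridge sphere in this way, and the other side dually, shows that $K$ has a GBP of weight $2b(K)$.
\end{ex}

\begin{lem}
\label{l:spheres}
Let $f$ be a GBP. Then every regular level of $f$ is a union of spheres. The two feet of each 1-handle lie on different spheres of the level just below it. The same is true of $-f$.
\end{lem}

\begin{proof}
As $\chi(S^3)=0$ we have $c_1-c_0=c_2-c_3$, and so $c_1=c_0-1$. Build $S^3$ by attaching the handles of $f$ in order. Components are created only by 0-handles and are joined only by 1-handles. Since $S^3$ is connected, each of the $c_0-1$ 1-handles must join two different components. This proves the second assertion. It also shows that each component of each sublevel set is simply connected, and hence is bounded by spheres. Finally, $-f$ is also a GBP.
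\end{proof}

\section{Amalgamations}
\label{s:amalgamation}

We now recover a bridge sphere from a GBP. The critical points of index 1 and 2 on $K$ are the only obstacle, and we begin by removing them. The cancellation below is Morse's, in the form explained in \cite{laudenbach}.

\begin{lem}
\label{l:cancel}
If $f$ is a GBP of $K$ with $k_1+k_2>0$ then there is a GBP of $K$ with the same weight for which $k_1+k_2$ is smaller.
\end{lem}

\begin{proof}
Call two critical points {\it adjacent} if they are joined by an arc of $K$ along which $f$ is monotone.

\begin{clm}
Either a point of index 0 is adjacent to a point of index 1, or a point of index 2 is adjacent to a point of index 3.
\end{clm}

\begin{proof}
If not then some component of $K$ contains only critical points of index 1 and 2. By Lemma \ref{l:spheres} the two arcs of $K$ which leave such a point do so through different level spheres. This component therefore maps to a locally injective loop in the Reeb tree of $f$, which is impossible.
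\end{proof}

Replacing $f$ by $-f$ if necessary, assume a point $m$ of index 0 is adjacent to a point $x$ of index 1. Choose $t$ slightly less than $f(x)$, and $\delta>0$, so that $[t-3\delta,f(x))$ contains no critical values. The two arcs of $K$ which descend from $x$ cross level $t$ in different spheres. Let $S$ be the sphere crossed by the arc that leads to $m$, and let $Y$ be the ball bounded by $S$ that contains $m$. Then $x \notin Y$. The other descending arc, followed down to level $t-3\delta$, misses $S$ and so also lies outside $Y$.

Choose a function $\varphi$ with $\varphi'>0$ which is the identity on $[t-\delta,\infty)$, is a translation near each critical value of $f$, and satisfies $\varphi(f(m))>t-2\delta$. Replace $f$ by $\varphi \circ f$ on $Y$. This changes neither the critical points nor their indices.

There is now an arc $J \subset K$ along which $f$ starts below $f(m)$, rises to $x$, falls to $m$, and then rises slightly. Extend the coordinates at $x$ and $m$ to a tubular neighborhood of $J$. Away from these two points $f-r^2$ is monotone along $J$, so we may redefine $z$ there to arrange that
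\[f=g(z)+r^2\]
throughout the neighborhood. Since $g$ starts below $f(m)$, there is a function $g_1 \le g$ with $g_1'>0$ which agrees with $g$ near the ends of $J$. Let $\omega(r)$ be a non-increasing cutoff function which equals 1 near $r=0$, and set
\[f_1=g+\omega \cdot (g_1-g)+r^2.\]
For $r>0$ we have $\partial f_1/\partial r=\omega' \cdot (g_1-g)+2r>0$, and on the axis $\partial f_1/\partial z>0$. Thus $f_1$ is adapted to $K$, and its critical points are those of $f$ other than $m$ and $x$. The contributions of $m$ and $x$ cancel in both $e$ and $w$.
\end{proof}

\begin{lem}
\label{l:amalgamate}
If $f$ is a GBP of $K$ then $2b(K) \le w(f)$.
\end{lem}

\begin{proof}
By Lemma \ref{l:cancel} we may assume $k_1=k_2=0$. Then $k_0=k_3=w(f)/2$. Choose a gradient-like vector field for $f$ which is tangent to $K$. Its flow lines in $K$ join points of index 0 to points of index 3. The stable and unstable manifolds of the points of index 1 and 2 therefore miss $K$, and can be put in general position by a perturbation supported away from $K$.

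The rearrangement theorem (Section 4 of \cite{milnor}) now gives a self-indexing function with the same gradient-like field, which differs from $f$ by a constant near each critical point. Its sublevel set at height $3/2$ is a connected union of $c_0$ 0-handles and $c_0-1$ 1-handles. The 1-handles miss $K$, and $k_0$ of the 0-handles contain an unknotted arc. This is a ball containing a trivial tangle with $k_0$ arcs. By symmetry so is its complement, and hence $b(K) \le k_0$.
\end{proof}

\section{Reducing Terraced Spheres}
\label{s:reducing}

Until Lemma \ref{l:zigzag} the sphere $Q$ may have any number of punctures.

\begin{dfn}
Let $f$ be a GBP of $K$, and let $Q$ be a sphere with corners which is transverse to $K$ and misses the critical points of $f$. We say $Q$ is {\it terraced} if its corners cut it into pieces of the following two kinds, with one piece of each kind at each corner.
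\begin{enumerate}
	\item A {\it plate} is a compact, connected subsurface of a level set of $f$.
	\item A {\it wall} is an annulus, disjoint from $K$, which meets each level in its range of heights transversely in one circle.
\end{enumerate}
A plate is {\it positive} if $B$ lies just above it and {\it negative} if $B$ lies just below it.
\end{dfn}

\begin{lem}
\label{l:terraced}
If $f$ is a GBP of $K$ then every sphere transverse to $K$ is isotopic to a terraced sphere.
\end{lem}

\begin{proof}
First move $Q$ off the critical points of $f$. At each puncture both $Q$ and the level surface are then transverse to $K$. We may therefore tilt $Q$ so that each puncture is a non-degenerate local extremum of $f|_Q$. Perturb $Q$ elsewhere so that $f|_Q$ is a Morse function with distinct critical values. Flatten a small disk about each local extremum. At each saddle the singular level curve is a figure eight. A regular neighborhood of it in $Q$ is a pair of pants, which we flatten onto a regular neighborhood of it in the level surface. What remains of $Q$ is a union of walls.
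\end{proof}

The first of our two reductions exchanges the order of the handles that lie on the two sides of a wall.

\begin{lem}
\label{l:swap}
Suppose $Q$ is terraced with respect to a GBP $f$, and that some wall joins two plates of the same sign. Then there is a GBP of the same weight, and an isotopy of $Q$ to a terraced sphere with one wall fewer.
\end{lem}

\begin{proof}
Let the wall $A$ run from height $t_0$ to height $t_1>t_0$. Since its two plates have the same sign, they leave $A$ on opposite sides. Hence for small $\epsilon$ the wall has a neighborhood
\[C=S^1 \times [-1,1] \times [t_0-\epsilon,t_1+\epsilon],\]
with coordinates $(\theta,s,t)$, such that $C$ misses $K$, $f|_C=t$, and $Q \cap C=S^1 \times Z$. Here $Z$ is the broken line in the $(s,t)$-rectangle with successive vertices
\[(-1,t_1),\quad (0,t_1),\quad (0,t_0),\quad (1,t_0).\]
We take $t_0-\epsilon$ and $t_1+\epsilon$ to be regular values.

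Let $N=f^{-1}[t_0-\epsilon,t_1+\epsilon]$. By Lemma \ref{l:spheres} each boundary circle of the annulus $\{s=0\}$ bounds a disk in $\partial N$. Pushing these disks out of $N$ completes the annulus to a sphere, which separates $S^3$. It follows that $s$ extends to a continuous function on $N$ which takes only the values $\pm 1$ outside $C$.

Choose a smooth function $\varphi(s,t)$ on the rectangle such that
\begin{itemize}
	\item $\partial \varphi/\partial t>0$, and $\varphi=t$ near the top and bottom edges,
	\item $\varphi$ does not depend on $s$ near $s=-1$ or near $s=1$,
	\item $\varphi(\pm 1,\cdot)$ is a translation near each critical value of $f$, and
	\item $\varphi(-1,t_1)=\varphi(1,t_0)$.
\end{itemize}
Let $f_1$ equal $\varphi(s,f)$ on $N$ and equal $f$ elsewhere. It has no critical points in $C$. Outside $C$ it is locally an increasing function of $f$. So $f_1$ is a GBP with the same critical points and indices as $f$, and outside $C$ the plates are still level and the walls are still transverse to the levels.

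The two ends of $Z$ lie on one level curve of $\varphi$, which is the graph of a function of $s$. Isotope $Z$ to this graph. The wall $A$ and its two plates have now become a single plate.
\end{proof}

The second reduction changes the sign of a small plate.

\begin{lem}
\label{l:flip}
Suppose $Q$ is terraced with respect to a GBP $f$, and that some plate $\Pi$ is a disk with at most one puncture. Then $f$ and $Q$ can be changed near $\Pi$, by a change of $f$ which preserves $e$ and $w$ and by an isotopy of $Q$, so that $\Pi$ is replaced by a disk plate of the opposite sign.
\end{lem}

\begin{proof}
Assume the wall attached to $\Pi$ descends from it. The other case follows by considering $-f$. Choose coordinates on a neighborhood of $\Pi$ in which $f=z-r^2$, the sphere $Q$ is a surface of revolution, and $K$ is either the $z$-axis or absent.

Let $g(z) \ge z$ agree with $z$ outside a short interval about the center of $\Pi$, and have just two critical points, a non-degenerate maximum followed by a non-degenerate minimum. With $\omega$ as in the proof of Lemma \ref{l:cancel}, set
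\[f_1=z+\omega \cdot (g(z)-z)-r^2.\]
Then $\partial f_1/\partial r<0$ for $r>0$. So $f_1$ has exactly two new critical points, of indices 3 and 2. Both lie on the axis and have the required form, and their contributions to $e$ and $w$ cancel.

Let $S$ be a small level sphere about the new point of index 3. In the half plane $r>0$ there is a path from the old wall to $S$ along which $f_1$ increases: approach the axis beneath the support of the modification, and then follow a gradient line close to the axis. Rotating this path gives a new top for the wall, which ends on a circle of $S$. This circle cuts $S$ into two disks, and we may cap off the wall with either one. Each choice gives a disk of revolution which meets the axis once, and hence a sphere isotopic to $Q$. The ball bounded by $S$ lies above both disks. It is on one side of the sphere for the first choice, and on the other side for the second. The two plates therefore have opposite signs.
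\end{proof}

\begin{dfn}
Fix a sphere transverse to $K$. Consider all pairs $(f,Q)$ in which $f$ is a GBP of weight $2b(K)$ and $Q$ is a terraced sphere isotopic to the given one. Such pairs exist by Example \ref{e:bridge} and Lemma \ref{l:terraced}. A pair with the fewest walls is called {\it irreducible}.
\end{dfn}

A plate is a {\it peak} if all of its walls descend from it, and a {\it pit} if they all ascend.

\begin{lem}
\label{l:zigzag}
Suppose $(f,Q)$ is irreducible and $Q$ is a Conway sphere. Then either $Q$ is a single plate, or its plates and walls form a chain
\[\Pi_0,\ A_1,\ \Pi_1,\ \dots,\ A_n,\ \Pi_n\]
with the following properties.
\begin{enumerate}
	\item The plates $\Pi_0$ and $\Pi_n$ are twice punctured disks, and the others are unpunctured annuli.
	\item The plates are alternately peaks and pits.
	\item After possibly exchanging the names of $B$ and $B'$, the ball $B$ lies above every peak and below every pit.
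\end{enumerate}
\end{lem}

\begin{proof}
Form the graph with a vertex for each plate and an edge for each wall. As $Q$ is a sphere this graph is a tree, and its leaves are the disk plates. Assume it has an edge. By Lemma \ref{l:swap} adjacent plates have opposite signs. If a leaf had at most one puncture then we could change its sign by Lemma \ref{l:flip}, and then remove its wall by Lemma \ref{l:swap}. So every leaf has at least two punctures. There are only four punctures in all, and (1) follows.

Suppose an annular plate has one ascending wall and one descending wall. Tilting it merges the three pieces into one wall, contrary to irreducibility. This proves (2). The signs also alternate along the chain, which gives (3).
\end{proof}

\begin{lem}
\label{l:disks}
Suppose $Q$ is a chain as in Lemma \ref{l:zigzag}. Then there are pairwise disjoint disks $D_1,\dots,D_n$, properly embedded in $B$, such that $D_i$ lies in a regular level of $f$ and $\partial D_i$ lies in the interior of $A_i$.
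\end{lem}

\begin{proof}
Let $T$ be the Reeb tree of $f|_B$. Each plate, and each level circle of each wall, maps to a point of $T$. Traveling along the chain thus defines a path in $T$. It is locally injective along each wall, since $f$ is monotone there.

Consider a plate $\Pi_i$ with $0<i<n$, and suppose it is a peak. A level just below $\Pi_i$ meets $A_i$ and $A_{i+1}$ in two circles. Since $B'$ lies below $\Pi_i$, these circles cobound an annulus of the level inside $B'$. If they also lay on one component of the level inside $B$, then the level would contain a non-separating curve. This would contradict Lemma \ref{l:spheres}. So the path arrives at the image of $\Pi_i$ along one edge of $T$ and leaves along another. The argument at a pit is the same.

The path is therefore injective. That is, no component of a level of $f|_B$ contains two different level circles of the walls. For each $i$ choose a regular level which crosses $A_i$ and contains no plate. Let $D_i$ be the component of this level in $B$ that meets $A_i$. It is a planar surface with one boundary circle, and so is a disk. Different $D_i$ correspond to different points of $T$, so they are disjoint.
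\end{proof}

\section{Convex Conway Spheres}
\label{s:convex}

This section is needed only for Theorem \ref{t:contact}. Let $\xi$ be the standard co-oriented contact structure on $S^3$. For an oriented link type $K$, let $\maxtb(K)$ be the largest Thurston--Bennequin number of a Legendrian representative. Let $\maxsl(K)$ be the largest self-linking number of a positively transverse representative. We use the following known results. For background on the first two see \cite{geiges}.

\begin{enumerate}
	\item[(C1)] (Giroux \cite{giroux}) A sphere $Q \subset (S^3,\xi)$ can be $C^\infty$-perturbed so that its characteristic foliation is Morse--Smale. The foliation then has no closed leaves, and $Q$ has a collar $Q \times (-\delta,\delta)$ on which
	\[\xi=\ker(u\,dt+\lambda)\]
	for a function $u$ and a 1-form $\lambda$ on $Q$. The function $u$ vanishes transversely along a single circle, and this circle separates the sources of the foliation from the sinks.
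	\item[(C2)] (Eliashberg \cite{eliashberg}) Two tight contact structures on a ball which agree near the boundary are isotopic relative to the boundary.
	\item[(C3)] (Dynnikov and Prasolov \cite{dp}) Let $K^*$ be the mirror image of $K$. The arc index of $K$ equals $-\maxtb(K)-\maxtb(K^*)$. The braid index of $K$ equals $-\frac12\left(\maxsl(K)+\maxsl(K^*)\right)$.
\end{enumerate}

The second formula in (C3) is the generalized Jones conjecture, proved in \cite{dp} and also in \cite{lm}, combined with Bennequin's theorem that every transverse link is transversely isotopic to a closed braid \cite{bennequin}.

Let $L$ be a Legendrian or positively transverse link, and let $Q$ be a Conway sphere for $L$. In the next two lemmas we allow isotopies of $Q$, and also Legendrian or transverse isotopies of $L$ which keep it transverse to $Q$.

\begin{lem}
\label{l:vertical}
We may assume $Q$ has a collar $Q \times \RR$ on which $\xi=\ker(u\,dt+\lambda)$ as in {\rm (C1)}, and which meets $L$ in $P \times \RR$. Moreover $u$ vanishes on $P$ if $L$ is Legendrian, and $\lambda$ vanishes on $P$ if $L$ is transverse.
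\end{lem}

\begin{proof}
We break the proof into two cases, and then lengthen the collar.

\medskip
\noindent {\bf Case 1.} {\it $L$ is transverse.} Near a puncture there are coordinates in which $\xi=\ker(dz+r^2d\theta)$ and $L$ is the $z$-axis. Tilt $Q$ so that it is locally the plane $z=0$. Each puncture is then a non-degenerate singularity of the characteristic foliation. Now apply (C1). There is still a singularity near each puncture, and a small isotopy of $L$ moves the puncture to it. Thus $\lambda$ vanishes on $P$. At each $p \in P$ both $L$ and $\{p\} \times (-\delta,\delta)$ are transverse to the plane $\xi_p=T_pQ$. A local transverse isotopy makes them agree near $p$.

\medskip
\noindent {\bf Case 2.} {\it $L$ is Legendrian.} Apply (C1). The punctures are regular points of the foliation, since $L$ is tangent to $\xi$ and transverse to $Q$. After a small isotopy of $L$ they lie on four different leaves, none of which is a separatrix. Each such leaf runs from a source to a sink, and so crosses the circle $u=0$. A contact Hamiltonian which vanishes on $Q$ generates a flow that preserves $Q$ and moves points along the leaves. Use such a flow to slide each puncture onto the circle $u=0$.

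For $p \in P$ the arc $\{p\} \times (-\delta,\delta)$ is now Legendrian. Choose coordinates at $p$ in which $\xi=\ker(dz-y\,dx)$ and $Q=\{x=0\}$. Both this arc and $L$ are locally the 1-jets of functions of $x$, and these 1-jets agree at $x=0$. Interpolating between the two functions gives a local Legendrian isotopy which makes the arcs agree near $p$.

\medskip
In either case, shrink $\delta$ so that $L$ meets the collar in $P \times (-\delta,\delta)$. Let $\varphi(t)$ be a bump function which is positive exactly on $(-\delta,\delta)$ and equals 1 near 0. The contact vector field with Hamiltonian $\varphi u$ is $\varphi\,\partial_t+Y$, where $Y \in \xi$ is dual, with respect to the differential of the contact form, to $-\varphi' u\,dt|_\xi$. Hence $dt(Y)=0$. Also $Y=0$ along $L$, because there either $u=0$ or $dt|_\xi=0$. The flow of this field identifies the collar with $Q \times \RR$, as required.
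\end{proof}

\begin{lem}
\label{l:symmetric}
Fix a mutation along $Q$. We may assume $Q$ has a collar $Q \times \RR$ which meets $L$ in $P \times \RR$, and that the mutation is given by an involution $\tau$ such that $\tau \times \id$ preserves $\xi$ on the collar.
\end{lem}

\begin{proof}
Begin with the collar of Lemma \ref{l:vertical}. If $L$ is Legendrian then all four punctures lie on the circle $u=0$. If $L$ is transverse then the sign of $u$ at a puncture is the sign of the intersection of $L$ with $Q$, so there are two punctures on each side of this circle. In either case we may identify $Q$ with the unit sphere so that $P$ is an orbit of $\Gamma$ and $\{u>0\}$ is the northern hemisphere. After multiplying the contact form by a positive function on $Q$, we may assume $u$ is the third coordinate. By Section \ref{s:mutation} the mutation is given by some $\tau \in \Gamma$. We have $u \circ \tau=\varepsilon u$, where $\varepsilon=\pm 1$.

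The form $u\,dt+\lambda$ is a positive contact form exactly when
\[u\,d\lambda+\lambda \wedge du>0\]
on $Q$. Since $\tau$ preserves orientation, $\varepsilon\tau^*\lambda$ also satisfies this inequality. The inequality is linear in $\lambda$. So for $0 \le s \le 1$ the forms
\[\alpha_s=u\,dt+\left(1-\frac s2\right)\lambda+\frac s2\,\varepsilon\tau^*\lambda\]
are all contact forms. The last one satisfies $(\tau \times \id)^*\alpha_1=\varepsilon\alpha_1$.

Gray's argument produces an isotopy $\psi_s$ of $Q \times \RR$ which carries $\ker \alpha_0$ to $\ker \alpha_s$. It is generated by the field $X_s \in \ker \alpha_s$ for which $d\alpha_s(X_s,\cdot)=-\dot\alpha_s$ on $\ker \alpha_s$. This field is $\RR$-invariant, and hence complete. We claim it is tangent to $P \times \RR$. If $L$ is transverse then $\dot\alpha_s$ vanishes there, and so does $X_s$. If $L$ is Legendrian then $\partial_t \in \ker \alpha_s$ there, and $d\alpha_s(X_s,\partial_t)=-\dot\alpha_s(\partial_t)=0$. So $X_s$ is a multiple of $\partial_t$.

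The spheres $\psi_s^{-1}(Q \times \{0\})$ therefore form an isotopy of Conway spheres. The last of these, with the collar given by $\psi_1^{-1}$, has the desired property.
\end{proof}

A field $\nu$ of normal lines along an oriented link has a self-linking number. In any diagram it is the writhe plus the twisting of $\nu$ relative to the blackboard framing.

\begin{lem}
\label{l:framing}
Suppose $L$ meets a collar of $Q$ in $P \times \RR$, and that $\nu$ is invariant there under $\tau \times \id$. Then $\nu$ induces a field of normal lines along the mutant with the same self-linking number.
\end{lem}

\begin{proof}
Identify $B'$ with the unit ball so that $\tau$ is the half turn about the vertical axis, the punctures lie on the equator, and $\nu$ is horizontal at the punctures. Isotope $L \cap B$ so that it projects outside the unit disk. The mutation now rotates the part of the diagram inside the unit disk, and possibly reverses all of its strands. Neither operation changes the sign of a crossing or the twisting of $\nu$.
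\end{proof}

\section{An Example}
\label{s:example}

We illustrate Section \ref{s:reducing} by comparing a summing sphere with a Conway sphere.

Suppose $Q$ is a level sphere of a GBP $f$. The count in the proof of Lemma \ref{l:spheres} shows that each of $B$ and $B'$ contributes at least $-1$ to $e(f)$, and so each contributes exactly $-1$. We may therefore replace either ball by a trivial tangle with $k$ arcs, built as in Example \ref{e:bridge}. The result is a GBP of a new link, in which the trivial tangle contributes $k$ to the weight.

First let $Q$ be the summing sphere of $K=K_1 \# K_2$, and let $(f,Q)$ be irreducible. As in the proof of Lemma \ref{l:zigzag}, if $Q$ had a wall then it would have at least four punctures. So $Q$ is a level sphere. Capping off each side with an unknotted arc and applying Lemma \ref{l:amalgamate} gives
\[2b(K_1)+2b(K_2) \le 2b(K)+2.\]
This is the difficult half of Schubert's theorem on the additivity of bridge number \cite{schubert}.

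Now let $K$ be the Kinoshita--Terasaka knot, which has bridge number three. Let $Q$ be the sphere along which it is a mutant of the Conway knot. Each side of $Q$ is a sum of two non-integral rational tangles. Each can thus be completed, by a trivial tangle with two arcs, to a Montesinos link of bridge number three \cite{bz}. If $Q$ were a level sphere of a GBP then, by Lemma \ref{l:amalgamate}, each side would contribute at least 4 to the weight. But an irreducible pair has weight 6. So the second alternative of Lemma \ref{l:zigzag} does occur.

\section{The Mutation Theorems}

\begin{thm}
\label{t:main}
If $K'$ is a mutant of a link $K \subset S^3$ then $K$ and $K'$ have the same bridge number.
\end{thm}

\begin{proof}
By symmetry it is enough to show $b(K') \le b(K)$. By Lemma \ref{l:amalgamate} it is enough to find a GBP of $K'$ of weight $2b(K)$. Let $(f,Q)$ be an irreducible pair, where $Q$ is isotopic to the sphere along which the mutation is performed.

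If $Q$ is a single plate then $f$ is constant on $Q$, with one ball above it and the other below. The restrictions of $f$ to $B$ and $B'$ fit together after the mutation to give the desired GBP.

Otherwise $Q$ is a chain as in Lemma \ref{l:zigzag}. Let $h_i$ be the height of $\Pi_i$, and fix a large number $H$. Set $H_i=H$ if $\Pi_i$ is a peak and $H_i=-H$ if it is a pit. We will change the function on each of $B$ and $B'$ so that $\Pi_i$ lies at height $H_i$, without changing the critical points or their indices.

The disks of Lemma \ref{l:disks} cut $B$ into balls $X_0,\dots,X_n$, where $\Pi_i \subset \partial X_i$. On $X_i$ add the constant $H_i-h_i$ to $f$. One of the two balls adjacent to $D_i$ contains a peak. This is the ball that lies just above $D_i$, because the wall $A_i$ rises toward that peak. For large $H$ the new function therefore jumps upward as one crosses $D_i$ in the direction of increasing $f$. In a collar of $D_i$ replace the jump by a steeply increasing function of $f$. We obtain a function $f_B$ on $B$ with no new critical points, either in $B$ or along $K \cap B$.

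The ball $B'$ lies below each peak and above each pit. Attach $\Pi_i \times [h_i,H]$ to $B'$ along each peak, and $\Pi_i \times [-H,h_i]$ along each pit. Extend $f$ over these products by the second coordinate, and extend $K$ vertically. This lengthens the walls, and does not change the tangle $(B',K \cap B')$. Call the resulting function $f_{B'}$.

On both balls each wall now runs monotonically from height $-H$ to height $H$. After an isotopy of the gluing map along the walls, $f_B$ and $f_{B'}$ restrict to the same function $h$ on $Q$. Identify $Q$ with the unit sphere so that
\begin{itemize}
	\item $\Pi_0$ and $\Pi_n$ are polar caps, and $P$ is an orbit of $\Gamma$,
	\item $h$ depends only on latitude, and
	\item reflection in the equator takes $\Pi_i$ to $\Pi_{n-i}$, and $h$ to $(-1)^n h$.
\end{itemize}
This is possible by (1) and (2) of Lemma \ref{l:zigzag}. By Section \ref{s:mutation} the mutation is given by some $\tau \in \Gamma$. This involution takes plates to plates and walls to walls, and $h \circ \tau=\varepsilon h$ for some $\varepsilon=\pm 1$.

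Glue $B'$ to $B$ by $\tau$, using the function $f_B$ on $B$ and $\varepsilon f_{B'}$ on $B'$. The two functions agree along $Q$. For either value of $\varepsilon$, the ball $B'$ lies below each plate of height $H$ and above each plate of height $-H$, while the reverse is true of $B$. So the functions fit together along the plates, the walls and the corners just as $f$ did. They define a Morse function $f'$ with no critical points near $Q$, which is monotone along $K'$ at each puncture.

The critical points of $f'$ are those of $f$, except that if $\varepsilon=-1$ then the points of index $i$ in $B'$ have become points of index $3-i$. Hence $f'$ is adapted to $K'$, $e(f')=e(f)=-2$, and $w(f')=w(f)=2b(K)$.
\end{proof}

\begin{thm}
\label{t:contact}
If $K'$ is a mutant of an oriented link $K \subset S^3$ then $K$ and $K'$ have the same maximal Thurston--Bennequin number, maximal self-linking number, arc index and braid index.
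\end{thm}

\begin{proof}
Let $L$ be a Legendrian or positively transverse representative of $K$. Choose $Q$ and $\tau$ as in Lemma \ref{l:symmetric}. Regluing $B'$ to $B$ by $\tau \times \id$ gives a contact structure $\xi'$ on $S^3$, and a Legendrian or transverse link $L'$ of type $K'$. If $\tau \times \id$ reverses the co-orientation of $\xi$, we reverse the co-orientation on $B'$. When $L$ is transverse this happens exactly when the orientation of $L \cap B'$ is reversed, so $L'$ is positively transverse.

Extend $\tau \times \id$ to a diffeomorphism of $B'$. It carries $\xi|_{B'}$ to a tight contact structure which agrees with $\xi$ near $Q$. By (C2), $\tau$ extends to a contactomorphism of $B'$. Hence $\xi'$ is the standard contact structure.

Suppose $L$ is Legendrian. Its contact framing is invariant under $\tau \times \id$, and induces the contact framing of $L'$. By Lemma \ref{l:framing} the two links have the same Thurston--Bennequin number.

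Suppose $L$ is transverse. Its self-linking number is that of any line field $\ell \subset \xi$ defined on all of $S^3$. We claim that $\ell$ can be chosen to be invariant under $\tau \times \id$ near $Q$. Give $\xi$ an invariant metric there, and let $\ell'$ be the image of $\ell$. As the collar is simply connected, $\ell'$ is obtained by rotating $\ell$ through a real valued angle function $\vartheta$.
\begin{itemize}
	\item Suppose the involution preserves the orientation of $\xi$. At a fixed point it acts on $\xi$ by $\pm 1$, so we may take $\vartheta=0$ at one such point. The function $\vartheta+\vartheta \circ (\tau \times \id)$ takes values in $\pi\mathbb Z$, and hence vanishes.
	\item Suppose it reverses the orientation of $\xi$. Then $\vartheta-\vartheta \circ (\tau \times \id)$ takes values in $\pi\mathbb Z$. It vanishes at a fixed point, and hence everywhere.
\end{itemize}
In both cases rotating $\ell$ through $\vartheta/2$ gives an invariant line field. Tapering this rotation off away from $Q$ proves the claim. Such an $\ell$ induces a line field in $\xi'$ on all of $S^3$. By Lemma \ref{l:framing}, $L$ and $L'$ have the same self-linking number.

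It follows that $\maxtb(K') \ge \maxtb(K)$ and $\maxsl(K') \ge \maxsl(K)$. Since $K$ is a mutant of $K'$, both are equalities. The mirror images of $K$ and $K'$ are also mutants, so the same equalities hold for them. The statements about the arc index and the braid index now follow from (C3).
\end{proof}

\end{document}
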